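\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\begin{document}

\title[Ancient Lagrangian flows with transverse blow-down]{Ancient Lagrangian mean curvature flows with transverse blow-down are stationary}
\author{Claude}
\date{Autonomous unpublished manuscript}

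\begin{abstract}
We prove that an ancient solution of Lagrangian mean curvature flow in $\C^n$ which has a transverse pair of planes as a blow-down is a pair of planes or a Lawlor neck. Nothing is assumed about exactness, Maslov class, Lagrangian angle, orientability or area ratios. More generally, an ancient solution is stationary if one blow-down is a multiplicity one cone with smooth link, or an oriented sum of special Lagrangian cones which meet only at the origin. The main tool is a monotonicity formula carried by the level sets of the Lagrangian angle.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of Lagrangian mean curvature flow (LMCF) are modelled on ancient solutions in $\C^n$, and one would like to recognise such a solution from its blow-down. The basic result is due to Lambert, Lotay and Schulze \cite[Theorem 1.1]{LLS}. They consider ancient solutions which are exact and almost calibrated and have bounded area ratios. If a blow-down is a transverse pair of planes, they show that the solution is a pair of planes or a Lawlor neck. Recently Chang, Qiu and Zhang \cite[Theorem B, Corollary 5.8]{CQZ1} weakened the almost calibrated condition to the existence of a bounded real-valued Lagrangian angle $\theta$.

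Both works develop the method of Neves \cite{Neves1,Neves2}, which rests on the fact that $\beta+2t\theta$ solves the heat equation when $\beta$ is a primitive of the Liouville form. They therefore need the flow to be exact and zero-Maslov. We show that all of these hypotheses can be dropped. Throughout, $n\geq2$ and flows are smooth and properly immersed.

\begin{theorem}\label{thm:main}
Let $(L_t)_{-\infty<t<0}$ be any ancient solution to LMCF in $\C^n$. Suppose that one blow-down is a union $P_1\cup P_2$ of two transverse multiplicity one planes. Then $L_t$ does not depend on $t$, and it is either
\begin{itemize}
\item[(a)] a translate of $P_1\cup P_2$, or
\item[(b)] a Lawlor neck, up to rigid motions.
\end{itemize}
\end{theorem}

\noindent Lawlor necks are recalled in Example \ref{ex:Lawlor}. For $n=2$ the family includes non-exact surfaces, and these do occur in (b).

The fact that the flow does not move holds for many more blow-downs.

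\begin{theorem}\label{thm:static}
Let $(L_t)_{-\infty<t<0}$ be an ancient solution to LMCF in $\C^n$. Suppose that one blow-down is, in the sense of Definition \ref{def:conv}, either
\begin{itemize}
\item[(i)] a multiplicity one cone which is smooth away from the origin, or
\item[(ii)] an oriented sum of special Lagrangian cones, any two of which meet only at the origin.
\end{itemize}
Then the flow is stationary, so each of its components is special Lagrangian.
\end{theorem}

\noindent In (ii) the flow is oriented, and the cones may have any singularities and multiplicities. The case of a single cone was proved in \cite[Proposition 4.5]{LLS} for zero-Maslov flows with a restriction on the range of $\theta$.

The condition on intersections in (ii) is sharp. The translators of Joyce--Lee--Tsui \cite{JLT} blow down to two planes with different angles which meet along a line. That situation is studied for exact flows in \cite{LSS,Yuan}, and we do not treat it here. The product of the grim reaper with $\R^{n-1}$ shows that multiplicity one is needed in (i).

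Our argument is local and uses a single scale, so it also applies to tangent flows.

\begin{theorem}\label{thm:sing}
Let $(L_t)_{0\leq t<T}$ be a solution to LMCF in $\C^n$, and suppose that one tangent flow at $(x_0,T)$ is as in {\rm(i)} or {\rm(ii)}. Then the distance from $\theta$ to the finite set of angles of the tangent flow tends to zero as $(x,t)\to(x_0,T)$.

If the tangent flow is a union of pairwise transverse multiplicity one planes whose angles are distinct modulo $\pi$, then the curvature is bounded near $(x_0,T)$.
\end{theorem}

\noindent The second assertion was known for two planes and zero-Maslov rational flows. See \cite[Corollary 4.3]{Neves2} for $n=2$, and \cite[Corollary 4.13]{CQZ2} for closed flows in all dimensions.

Our replacement for $\beta$ is the identity
\begin{equation}\label{eq:intro}
\frac{\rd}{\rd t}\int_{L_t}\chi(\theta)\ip{H}{\bx}=n\int_{L_t}\chi(\theta)|H|^2,
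\end{equation}
where $\chi$ is any function on the circle and $\bx$ is the position vector. For $\chi=1$ and a closed flow, this is the usual formula for the decay of area. If instead $\chi$ vanishes near the angles of a cone to which the flow is close, then \eqref{eq:intro} sees only the region near the vertex where $\theta$ passes from one value to another. No spatial cut-off is then needed.

After fixing conventions in Section \ref{sec:prelim}, we prove \eqref{eq:intro} in Section \ref{sec:level}. There we combine it with the Michael--Simon inequality and an iteration of De Giorgi type to show that a small transition region must be empty. In Section \ref{sec:cones} we deduce that the Lagrangian angle converges uniformly across the vertex.

Theorem \ref{thm:main} then reduces to the classification of special Lagrangians asymptotic to two transverse planes, which is not new. For $n=2$ it is in \cite{LLS}. For $n\geq 3$ the exact case is due to Imagi, Joyce and Oliveira dos Santos \cite{IJO}. The general case follows from the recent preprints of Li--Wang \cite[Theorem 1.1]{LW} and Chang--Qiu--Zhang \cite[Theorem 1.2]{CQZ3}. We give a short proof of the case we need in Section \ref{sec:SL}, so that our theorems depend only on published results. The three theorems are proved in Section \ref{sec:app}.

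\section{Preliminaries}\label{sec:prelim}

Here we collect our conventions and the standard results that we use.

\subsection{Lagrangian mean curvature flow}
Let $z_j=x_j+iy_j$ be the coordinates on $\C^n$, let $J$ be the complex structure, and let $\Omega=\rd z_1\wedge\dots\wedge\rd z_n$. A \emph{solution to LMCF} is a smooth family of Lagrangian immersions $F_t:L\to\C^n$ with $(\partial_tF)^\perp=H$, such that $F$ is proper over compact time intervals. The manifold $L$ has no boundary and need not be connected or orientable. We write $L_t$ for the time slices and $\mu_t$ for their area measures. Subsets, components and integrals are always taken on $L$.

The \emph{Lagrangian angle} $\theta:L\to\R/\pi\Z$ is defined by $\Omega|_L=\pm e^{i\theta}\vol$. If $L$ is oriented, then $\Omega|_L=e^{i\theta}\vol$ defines $\theta$ in $\R/2\pi\Z$. If this function is constant, $L$ is \emph{special Lagrangian}. We have (see \cite{Neves2})
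\begin{equation}\label{eq:theta}
H=J\nabla\theta,\qquad \Big(\frac{\rd}{\rd t}-\Delta\Big)\theta=0,
\end{equation}
where the time derivative is taken in the normal direction.

A \emph{blow-down sequence} of an ancient solution is $L^i_s=\sigma_i^{-1}L_{\sigma_i^2s}$, where $\sigma_i\to\infty$. A \emph{blow-up sequence} at $(x_0,T)$ is $L^i_s=\sigma_i(L_{T+\sigma_i^{-2}s}-x_0)$. Their limits are called blow-downs and tangent flows. We only need convergence on $[-4,0)$.

\begin{defn}\label{def:conv}
Let $(L^i_s)_{-4\leq s<0}$ be a sequence of solutions to LMCF.
\begin{itemize}
\item[(i)] Let $C$ be a closed cone such that $C\setminus\{0\}$ is a smooth embedded $n$-manifold. The sequence converges to $C$ with multiplicity one if, for each $s$, the measures $\mu^i_s$ converge weakly to the area measure of $C$.
\item[(ii)] Let $C_1,\dots,C_N$ be special Lagrangian integral currents which are cones, with angles $\vartheta_j\in\R/2\pi\Z$ and mass measures $\|C_j\|$. The sequence converges to their oriented sum if the flows are oriented and
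\[
\int_{L^i_s}f(\theta)\varphi\longrightarrow\sum_{j=1}^Nf(\vartheta_j)\int\varphi\,\rd\|C_j\|
\]
for each $s$, each $f\in C(\R/2\pi\Z)$ and each $\varphi\in C_c(\C^n)$.
\end{itemize}
\end{defn}

\noindent For zero-Maslov flows with bounded angle and area ratios, every blow-down sequence subconverges to an oriented sum of special Lagrangian cones \cite[Theorem 3.1]{LLS}.

\subsection{Standard estimates}
The integral of $(8n+10-|\bx|^2-2n(s+4))_+^3$ is nonincreasing along a mean curvature flow \cite[Chapter 4]{Ecker}. Hence, in either case of Definition \ref{def:conv}, there is $A$ such that
\begin{equation}\label{eq:area}
\mu^i_s(B_3)\leq A\quad\text{for all $i$ and all $s\in[-4,0)$.}
\end{equation}
White's regularity theorem \cite{White} and the localised monotonicity formula \cite[Chapter 4]{Ecker} have the following well-known consequence.

\begin{lem}\label{lem:White}
Let $(L^i_s)_{a\leq s<0}$ be smooth mean curvature flows, proper in an open set $U$. Suppose that for each $s$ their area measures converge in $U$ to that of a fixed smooth, properly embedded submanifold $\Sigma\subset U$. Then the flows converge smoothly to the stationary flow $\Sigma$, uniformly on $K\times[a',0)$ for each compact $K\subset U$ and each $a'>a$.
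\end{lem}

Let $v\geq0$ be a compactly supported Lipschitz function on an immersed $n$-manifold, and put $q=\frac{2n}{n-1}$. The Michael--Simon inequality \cite{MS} applied to $v^2$, and H\"older's inequality, give
\begin{equation}\label{eq:Sob}
\|v\|_q^2\leq C(n)\|v\|_2\Big(\int|\nabla v|^2+|H|^2v^2\Big)^{1/2},\qquad
\|v\|_2^2\leq\mu(\{v>0\})^{1/n}\|v\|_q^2.
\end{equation}
We also use De Giorgi's iteration lemma. If $Y_k\geq0$ satisfy $Y_{k+1}\leq C16^kY_k^{1+\gamma}$ with $\gamma>0$, and $Y_0$ is small in terms of $C$ and $\gamma$, then $Y_k\to0$.

\subsection{Lawlor necks}
Write $P_0=\R^n$ and $P_\phi=e^{i\phi}\R^n$, where $e^{i\phi}=\diag(e^{i\phi_j})$.

\begin{ex}\label{ex:Lawlor}
For $n\geq3$ and $a_1,\dots,a_n>0$, put $p(s)=s^{-2}\big(\prod_j(1+a_js^2)-1\big)$ and
\[
\psi_j(s)=\int_{-\infty}^s\frac{a_j\,\rd\tau}{(1+a_j\tau^2)\sqrt{p(\tau)}},\qquad
w_j(s)=e^{i\psi_j(s)}\sqrt{a_j^{-1}+s^2}.
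\]
The \emph{Lawlor neck}
\[
N=\{(w_1(s)\xi_1,\dots,w_n(s)\xi_n):s\in\R,\ \xi\in\mathcal S^{n-1}\}
\]
is a properly embedded special Lagrangian asymptotic to $P_0\cup P_\phi$, where $\phi_j=\psi_j(\infty)$. Every $\phi\in(0,\pi)^n$ with $\sum\phi_j=\pi$ occurs, and dilations of Lawlor necks are Lawlor necks. See \cite{Lawlor} and \cite[\S3.3]{IJO}.

For $n=2$, by a Lawlor neck we mean a special Lagrangian obtained by hyperk\"ahler rotation from a conic $\{\ell_1\ell_2=c\}$. Here $\ell_1,\ell_2$ are independent complex linear functions and $c\in\C\setminus\{0\}$. These are the surfaces $L_\phi(a+ib)$ of \cite{LLS}.
\end{ex}

\section{Level sets of the Lagrangian angle}\label{sec:level}

This section contains the main new estimate. If an arc of angles is not attained on the boundary of a ball, and is attained on little area inside it, then the middle of the arc soon ceases to be attained at all.

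\subsection{Monotonicity}

\begin{lem}\label{lem:mono}
Let $L_t$ be a solution to LMCF and let $\chi\in C^\infty(\R/\pi\Z)$. On any time interval during which $\theta\notin\spt\chi$ on $L_t\cap\partial B_1$, we have
\[
\frac{\rd}{\rd t}\int_{L_t\cap B_1}\chi(\theta)\ip{H}{\bx}=n\int_{L_t\cap B_1}\chi(\theta)|H|^2.
\]
\end{lem}

\begin{proof}
By a partition of unity we may assume that $\chi$ is supported in a short open arc, which we identify with an interval in $\R$. On the part of $L_t\cap B_1$ where $\theta$ lies in this arc, $\theta$ is then real-valued. We orient this part by requiring $\Omega=e^{i\theta}\vol$. The function $\chi(\theta)$ has compact support there, locally uniformly in time.

Write a vector $X$ along $L_t$ as $X^\top+JY$ with $Y$ tangent. As $\Omega$ is complex linear, $\Imm(e^{-i\theta}X\lrcorner\Omega)$ restricts to $Y\lrcorner\vol$. By \eqref{eq:theta},
\begin{equation}\label{eq:contr}
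\rd\theta\wedge\Imm(e^{-i\theta}X\lrcorner\Omega)|_{L_t}=\ip{\nabla\theta}{Y}\vol=\ip{H}{X}\vol.
\end{equation}
On $\C^n\times\R$, with last coordinate $\vartheta$, consider the $n$-form
\[
\alpha=\chi(\vartheta)\,\rd\vartheta\wedge\Imm(e^{-i\vartheta}\bx\lrcorner\Omega).
\]
Since $\rd(\bx\lrcorner\Omega)=n\Omega$, we have $\rd\alpha=-n\chi(\vartheta)\,\rd\vartheta\wedge\Imm(e^{-i\vartheta}\Omega)$.

Let $G_t=(F_t,\theta)$. By \eqref{eq:contr}, $G_t^*\alpha=\chi(\theta)\ip{H}{\bx}\vol$. Cartan's formula and Stokes' theorem give
\[
\frac{\rd}{\rd t}\int G_t^*\alpha=\int G_t^*(\partial_tG\lrcorner\rd\alpha)
=n\int\chi(\theta)\Big[\rd\theta\wedge\Imm(e^{-i\theta}\partial_tF\lrcorner\Omega)-\partial_t\theta\,\Imm(e^{-i\theta}\Omega)\Big].
\]
The second term in the bracket vanishes on $L_t$. By \eqref{eq:contr} the first is $|H|^2\vol$.
\end{proof}

\subsection{A gap theorem}

\begin{prop}\label{prop:gap}
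Given $A>0$ and $\ell\in(0,1]$, there is $\varepsilon=\varepsilon(n,A,\ell)>0$ with the following property. Let $(L_s)_{-3\leq s<0}$ be a solution to LMCF and let $\vartheta\in\R/\pi\Z$. Suppose that, for all $s$, we have $\mu_s(B_2)\leq A$ and $\dist(\theta,\vartheta)\geq\ell$ on $L_s\cap\partial B_1$. Suppose also that
\[
\int_{-3}^{-1}\mu_s\big(B_1\cap\{\dist(\theta,\vartheta)<\ell\}\big)\,\rd s\leq\varepsilon.
\]
Then $\dist(\theta,\vartheta)\geq\ell/8$ on $L_s\cap B_1$ for all $s\in[-2,0)$.
\end{prop}

\begin{proof}
Constants $C$ depend only on $n$, $A$ and $\ell$. For $0<r\leq\ell$, set
\[
U_r(s)=L_s\cap B_1\cap\{\dist(\theta,\vartheta)<r\},\quad m_r(s)=\mu_s(U_r(s)),\quad D_r(s)=\int_{U_r(s)}|H|^2.
\]

\noindent\textbf{Step 1:} \emph{Two inequalities.}
Given $0<r'<r\leq\ell$, choose a smooth $\chi:\R/\pi\Z\to[0,1]$ which equals $1$ within distance $r'$ of $\vartheta$, is supported at distance less than $r$, and satisfies $|\chi'|\leq2/(r-r')$. Integrating Lemma \ref{lem:mono} and using Cauchy--Schwarz gives, for $a<b$,
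\begin{equation}\label{eq:A}
\int_a^bD_{r'}\,\rd s\leq\big(m_r(a)D_r(a)\big)^{1/2}+\big(m_r(b)D_r(b)\big)^{1/2}.
\end{equation}
The function $v=\chi(\theta)$ has compact support in $L_s\cap B_1$. By \eqref{eq:Sob} and the area bound, $\|v\|_q^2\leq C\int|\nabla v|^2+|H|^2v^2$. Since $|\nabla\theta|=|H|$, we obtain
\begin{equation}\label{eq:B}
m_{r'}(s)\leq C\big((r-r')^{-2}D_r(s)\big)^{\frac n{n-1}}.
\end{equation}

\smallskip
\noindent\textbf{Step 2:} \emph{The set $U_{\ell/8}(s_0)$ is empty for some $s_0\leq-2$.}
Put
\[
r_k=\tfrac\ell4(1+2^{-k}),\qquad\tau_k=\tfrac14+2^{-k-1},\qquad E_k=\int_{-2-\tau_k}^{-2+\tau_k}D_{r_k}\,\rd s.
\]
We first show that $E_0$ is small. For $\varphi\in C_c^\infty(B_2)$ with $\varphi=1$ on $B_1$, we have
\[
\frac{\rd}{\rd s}\int_{L_s}\varphi^2\leq-\frac12\int_{L_s}\varphi^2|H|^2+2\int_{L_s}|D\varphi|^2.
\]
Hence $\int_{-3}^{-1}D_\ell\leq C$, and so $\int_{-3}^{-1}(m_\ell D_\ell)^{1/2}\leq C\sqrt\varepsilon$. Choose $a\in[-3,-\frac{11}4]$ and $b\in[-\frac54,-1]$ at which $(m_\ell D_\ell)^{1/2}\leq C\sqrt\varepsilon$. Then \eqref{eq:A} gives $E_0\leq C\sqrt\varepsilon$.

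Now let $k\geq0$. Choose $a\in[-2-\tau_k,-2-\tau_{k+1}]$ and $b\in[-2+\tau_{k+1},-2+\tau_k]$ at which $D_{r_k}\leq2^{k+2}E_k$. Let $r=\frac12(r_k+r_{k+1})$. By \eqref{eq:B}, at both times $m_r\leq C(8^kE_k)^{n/(n-1)}$. Applying \eqref{eq:A} with $r'=r_{k+1}$ yields
\[
E_{k+1}\leq C(8^kE_k)^{\frac n{2n-2}}(2^kE_k)^{\frac12}\leq C16^kE_k^{1+\frac1{2n-2}}.
\]
If $\varepsilon$ is small, it follows that $E_k\to0$. Thus $D_{\ell/4}(s_0)=0$ for some $s_0\in[-\frac94,-2]$. By \eqref{eq:B} the open set $U_{\ell/8}(s_0)$ has measure zero, so it is empty.

\smallskip
\noindent\textbf{Step 3:} \emph{It stays empty.}
Let $s_1\leq0$ be maximal such that $\theta\neq\vartheta$ on $L_s\cap\overline{B_1}$ for $s_0\leq s<s_1$. Properness gives $s_1>s_0$. On this region $\theta-\vartheta$ lifts to a solution of the heat equation with values in $(0,\pi)$. It lies in $[\ell/8,\pi-\ell/8]$ at time $s_0$ and on $\partial B_1$. By the maximum principle it lies in this interval throughout. If $s_1<0$, then $\theta=\vartheta$ at some point of $L_{s_1}\cap B_1$, which contradicts these bounds. Hence $s_1=0$.
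\end{proof}

\section{Flows close to cones}\label{sec:cones}

We now verify the hypotheses of Proposition \ref{prop:gap} for the limits in Theorem \ref{thm:static}.

\subsection{A pointwise bound for the angle}
For singular cones we need a substitute for Lemma \ref{lem:White}. For zero-Maslov flows one would apply Huisken's formula to a convex function of $\theta$, as in \cite{Neves1}. The circle carries no nonconstant convex function, but it is enough to have $f''+f\geq0$. For an oriented flow, we write $|\theta|\in[0,\pi]$ for the distance from $\theta$ to $0$ in $\R/2\pi\Z$.

\begin{lem}\label{lem:DG}
Given $0\leq a<b<\frac\pi2$, there is $\varepsilon=\varepsilon(n,a,b)>0$ with the following property. If an oriented solution $(L_s)_{-1\leq s<0}$ to LMCF satisfies
\[
\int_{-1}^0\mu_s(B_1\cap\{|\theta|>a\})\,\rd s\leq\varepsilon,
\]
then $|\theta|\leq b$ on $L_s\cap B_{1/2}$ for all $s\in[-\frac12,0)$.
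\end{lem}

\begin{proof}
Put $a_k=b-2^{-k}(b-a)$, $\rho_k=\frac12(1+2^{-k})$ and $Q_k=B_{\rho_k}\times[-\rho_k,0)$. Let $Y_k$ be the measure of $Q_k\cap\{|\theta|>a_k\}$ with respect to $\rd\mu_s\,\rd s$.

Fix $k$. Let $w$ equal $0$ on $[0,a_k]$, $1$ on $(a_k,\frac\pi2]$, and $1-\sin a_k$ on $(\frac\pi2,\pi]$. Define
\[
f(\vartheta)=\int_0^\vartheta w(\tau)\sin(\vartheta-\tau)\,\rd\tau,\qquad0\leq\vartheta\leq\pi.
\]
Then $f''+f=w$, $f'(0)=0$ and $f'(\pi)=-\int_0^\pi w\cos\tau\,\rd\tau=0$. So $f$ extends to an even $C^{1,1}$ function on $\R/2\pi\Z$, with $|f|,|f'|\leq\pi$. Let $\kappa=1-\sin b$. Since $w\geq\kappa$ on $(a_k,\pi]$, we have $f(\theta)\geq c\kappa(|\theta|-a_k)_+^2$ for a universal $c>0$.

Let $0\leq\varphi\leq1$ be a cut-off which is $1$ on $Q_{k+1}$ and vanishes near the parabolic boundary of $Q_k$, with $|D\varphi|^2+|\partial_s\varphi|\leq C4^k$. Using \eqref{eq:theta} and integrating by parts,
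\begin{align*}
\frac{\rd}{\rd s}\int_{L_s}f(\theta)\varphi^2
&=\int_{L_s}-(f''+f)|H|^2\varphi^2-2f'\varphi\ip{\nabla\theta}{\nabla\varphi}+2f\varphi\big(\partial_s\varphi+\ip{D\varphi}{H}\big)\\
&\leq\int_{L_s\cap B_{\rho_k}\cap\{|\theta|>a_k\}}-\frac\kappa2|H|^2\varphi^2+C4^k.
\end{align*}
Hence $v=(|\theta|-a_k)_+\varphi$ satisfies
\[
\sup_s\int_{L_s}v^2+\iint|\nabla v|^2+|H|^2v^2\leq C4^kY_k.
\]
Let $m(s)=\mu_s(\{v>0\})$. As $n\geq2$, we have $\int m^{2/n}\,\rd s\leq Y_k^{2/n}$. Thus \eqref{eq:Sob} gives
\[
\iint v^2\leq C\sup_s\|v\|_2\Big(\int m^{2/n}\,\rd s\Big)^{1/2}\Big(\iint|\nabla v|^2+|H|^2v^2\Big)^{1/2}\leq C4^kY_k^{1+\frac1n}.
\]
On the set defining $Y_{k+1}$ we have $v\geq2^{-k-1}(b-a)$, so $Y_{k+1}\leq C16^kY_k^{1+1/n}$. For small $\varepsilon$ we get $Y_k\to0$, and the claim follows by continuity of $\theta$.
\end{proof}

\subsection{Uniform convergence of the angle}

\begin{theorem}\label{thm:local}
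Suppose that $(L^i_s)_{-4\leq s<0}$ converges as in Definition \ref{def:conv}. In case {\rm(ii)}, suppose that the supports of any two of the cones meet only at the origin. Then the angles of the limit form a finite set $\Theta\subset\R/\pi\Z$, and
\[
\lim_{i\to\infty}\ \sup_{-2\leq s<0}\ \sup_{L^i_s\cap B_1}\dist(\theta,\Theta)=0.
\]
\end{theorem}

\begin{proof}
Fix $\ell\in(0,1]$. We claim that
\begin{gather}
\dist(\theta,\Theta)\leq\ell\ \text{ on }L^i_s\cap\partial B_1\text{ for all $s\in[-3,0)$, if $i$ is large,}\label{eq:bdry}\\
\int_{-3}^{-1}\mu^i_s\big(B_1\cap\{\dist(\theta,\Theta)>\ell\}\big)\,\rd s\longrightarrow0.\label{eq:meas}
\end{gather}

In case (i), Lemma \ref{lem:White} applies in $\C^n\setminus\{0\}$. So $C\setminus\{0\}$ is a minimal Lagrangian, its angle is constant on each of its finitely many components, and \eqref{eq:bdry} holds. For any $r>0$, the set in \eqref{eq:meas} lies in $B_r$ when $i$ is large. Also $\mu^i_s(B_r)\to\mathcal H^n(C\cap B_1)r^n$. So the integrand in \eqref{eq:meas} tends to zero for each $s$, and \eqref{eq:area} allows us to use dominated convergence.

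In case (ii), \eqref{eq:meas} follows from the definition and \eqref{eq:area}. Given $x\in\partial B_1$, choose $\rho\in(0,1)$ and $j$ so that $B_{2\rho}(x)$ meets none of the cones other than $C_j$. The spacetime measure of $\{|\theta-\vartheta_j|>\ell/2\}$ in $B_\rho(x)\times[-4,0)$ then tends to zero. After a unitary rotation and a rescaling, we may apply Lemma \ref{lem:DG} on $B_\rho(x)\times[s_0-\rho^2,s_0)$ for every $s_0\in[-3,0]$. For large $i$ this gives $|\theta-\vartheta_j|\leq\ell$ on $B_{\rho/2}(x)\times[-3,0)$. Finitely many such balls cover $\partial B_1$, which proves \eqref{eq:bdry}.

By \eqref{eq:area}, \eqref{eq:bdry} and \eqref{eq:meas}, once $i$ is large Proposition \ref{prop:gap} applies to every $\vartheta$ with $\dist(\vartheta,\Theta)\geq2\ell$. No such value is therefore taken in $B_1\times[-2,0)$. As $\ell$ was arbitrary, the theorem follows.
\end{proof}

\section{Special Lagrangians with two planar ends}\label{sec:SL}

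In this section $n\geq3$. We prove the following special case of the results of \cite{LW,CQZ3}.

\begin{theorem}\label{thm:SL}
Let $L$ be a connected, properly immersed special Lagrangian in $\C^n$ with bounded area ratios. If a blow-down of $L$ is a pair of transverse multiplicity one planes, then $L$ is a Lawlor neck up to rigid motions.
\end{theorem}

Several ideas below are shared with those papers. The description of the neck as a gradient graph appears in \cite[\S4]{LW}. Both papers compare calibrations at infinity, following work of J.~Lee (see \cite[\S1.4]{CQZ3}). The forms in \S\ref{ss:middle} are infinitesimal versions of Nance's calibrations \cite{Nance}, which \cite{CQZ3} uses for the same purpose.

After a unitary transformation, the planes are $P_0$ and $P_\phi$, where $\phi_j\in(0,\pi)$ and $\sum\phi_j=k\pi$ with $1\leq k\leq n-1$. We orient $L$ so that $\Omega|_L=\vol$. Multiplication by $e^{-i\phi}$ replaces $k$ by $n-k$, so we may assume $k\leq n-2$.

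\subsection{Linear algebra}
Represent an oriented special Lagrangian plane of angle $0$ by a matrix $U\in\mathrm{SU}(n)$ whose columns are an oriented orthonormal basis. The symmetric unitary matrix $V=UU^T$ determines the plane, as the fixed set of $z\mapsto V\bar z$. For gradients along the plane,
\begin{equation}\label{eq:grad}
|\nabla y_j|^2=\tfrac12(1-\Ree V_{jj}),\qquad\ip{\nabla x_j}{\nabla y_j}=\tfrac12\Imm V_{jj}.
\end{equation}
For $I\subset\{1,\dots,n\}$, let $v_I$ be the principal minor of $V$ indexed by $I$. Let $\Omega_I$ be obtained from $\Omega$ by replacing $\rd z_j$ with $\rd\bar z_j$ for $j\notin I$. Then $\Omega_I$ restricts to $v_I\vol$ on the plane. To see this, conjugate the rows of $U$ outside $I$ and multiply on the right by $U^T$.

The first part of the next lemma is a version of Morgan's torus lemma (see \cite{DHM}). Let $\mathbb T=\{\zeta\in\C^n:|\zeta_j|=1,\ \prod\zeta_j=1\}$ and $\zeta_I=\prod_{j\in I}\zeta_j$.

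\begin{lem}\label{lem:torus}
For each such plane there is a finitely supported probability measure $\nu$ on $\mathbb T$ with $v_I=\int\zeta_I\,\rd\nu$ for all $I$. If $\nu$ is supported on $\{(1,\dots,1),\eta\}$, where $\eta_j\neq1$ for all $j$, then $V=\mathrm{Id}$ or $V=\diag(\eta_j)$.
\end{lem}

\begin{proof}
By the singular value decomposition of the real linear map $z_1$, we may choose the basis $u_1,\dots,u_n$ so that $z_1(u_a)=0$ for $a\geq3$ and $z_1(u_1)\perp z_1(u_2)$ in $\R^2$. If $z_1(u_1)$ or $z_1(u_2)$ vanishes, the plane splits off a line in the first coordinate. Otherwise, unitarity of the basis gives
\[
u_1=\cos\tau\,e+\sin\tau\,f,\qquad u_2=\sin\tau\,ie-\cos\tau\,if,
\]
where $e$ is a unit vector in the first coordinate line and $f$ is a unit vector in $\{z_1=0\}$. For every $I$ we then have
\[
\Omega_I(u_1,\dots,u_n)=\cos^2\tau\,\Omega_I(e,-if,u_3,\dots,u_n)+\sin^2\tau\,\Omega_I(f,ie,u_3,\dots,u_n).
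\]
The two frames on the right are unitary. They have the same complex determinant, which is therefore $1$, and they split off a line in the first coordinate. Repeating this in the other coordinates gives a convex combination of planes for which $V$ is diagonal. This defines $\nu$.

For the second claim, let $\nu$ have weights $1-t$ and $t$, and put $d_j=|1-\eta_j|>0$. Then $1-|V_{jj}|^2=t(1-t)d_j^2$. For $l\neq j$ we have $|V_{jl}|^2=|V_{jj}V_{ll}-v_{\{j,l\}}|=t(1-t)d_jd_l$. As $V$ is unitary, $t(1-t)\big(d_j-\sum_{l\neq j}d_l\big)=0$. Taking $d_j$ minimal and using $n\geq3$, we get $t\in\{0,1\}$.
\end{proof}

For $m\geq3$ and $\alpha\in(0,\pi)^m$ with $\sum\alpha_l=\pi$, define a real affine function on $\C^m$ by
\[
Q_\alpha(\zeta)=\sum_{l=1}^m\frac{\cos\alpha_l-\Ree(e^{-i\alpha_l}\zeta_l)}{\sin\alpha_l}.
\]
The following is a classical discrete form of Wirtinger's inequality.

\begin{lem}\label{lem:Wirt}
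If $|\zeta_l|=1$ and $\prod\zeta_l=1$, then $Q_\alpha(\zeta)\geq0$. Equality holds exactly when $\zeta=(1,\dots,1)$ or $\zeta=(e^{2i\alpha_1},\dots,e^{2i\alpha_m})$.
\end{lem}

\begin{proof}
Let $t_l=\alpha_1+\dots+\alpha_l$. Define $g$ on $[0,\pi]$ by $g(0)=1$, $g(t_l)=e^{-i\alpha_l}\zeta_lg(t_{l-1})$, and $g''+g=0$ between these points. Then $g(\pi)=-g(0)$ and $2Q_\alpha(\zeta)=\int_0^\pi|g'|^2-|g|^2$. Expanding $g$ in the functions $e^{i(2j+1)t}$ shows that this is nonnegative, and zero exactly when $g=c_+e^{it}+c_-e^{-it}$. Since $|g|=1$ at three distinct points modulo $\pi$, equality forces $c_+c_-=0$.
\end{proof}

\subsection{Asymptotics}
We write $f=O(r^\delta)$ if $|D^jf|\leq C_jr^{\delta-j}$ for all $j$, where $r=|x|$. Let $\omega_n$ be the volume of the unit ball in $\R^n$.

\begin{lem}\label{lem:ends}
After a translation, outside a compact set $L$ consists of two graphs $E_0=\{x+i\nabla f_0(x)\}$ and $E_1=e^{i\phi}\{x+i\nabla f_1(x)\}$ over $\{x\in\R^n:r>R_0\}$. For some constants $c_0,c_1$ they satisfy
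\[
\nabla f_e=\frac{c_e\,x}{\omega_nr^n}+O(r^{-n}),\qquad e=0,1.
\]
\end{lem}

\begin{proof}
By \cite[Theorem 5.1]{LLS}, outside a compact set $L$ is a normal graph over the planes, of height at most $Cr^{\delta-1}$ for some $\delta\in(1,2)$. Elliptic estimates give the corresponding bounds on derivatives. Each end is Lagrangian and simply connected, so it is the graph of $\nabla f$ for some $f=O(r^\delta)$.

The equation $\operatorname{tr}\arctan D^2f=0$ gives $\Delta f=O(r^{3\delta-6})$. For any non-integer $\delta'\in(3\delta-4,2)$ we can solve $\Delta h=\Delta f$ with $h=O(r^{\delta'})$. Expanding the harmonic function $f-h$ shows that $f$ is the sum of an affine function, a multiple of $r^{2-n}$, and a term $O(r^{\max(\delta',1-n)})$. We subtract the affine function and repeat. After finitely many steps the error is $O(r^{1-n})$. The two ends are thus asymptotic to transverse affine planes, and we translate their common point to the origin.
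\end{proof}

Let $L_R$ be the compact part of $L$ bounded by the two graphs over $\{r=R\}$. Write $\phi_I=\sum_{j\in I}\phi_j$.

\begin{lem}\label{lem:int}
We have $c_0=-c_1=:c$. As $R\to\infty$, the volume of $L_R$ is $2\omega_nR^n+o(1)$, and
\[
\int_{L_R}v_I=\omega_nR^n(1+e^{2i\phi_I})+ic(2|I|-n)(1-e^{2i\phi_I})+o(1).
\]
\end{lem}

\begin{proof}
Extend $\nabla f_e$ from $\{r=R\}$ to a vector field on the ball whose derivative is $c_e\omega_n^{-1}R^{-n}\mathrm{Id}$, up to an error at most $CR^{-n-1}$. The graphs of these two fields, the second oriented with the sign $(-1)^k$, have the same boundary as $L_R$. Since $\Omega_I$ is exact,
\[
\int_{L_R}v_I=\omega_nR^n+ic_0(2|I|-n)+e^{2i\phi_I}\big(\omega_nR^n+ic_1(2|I|-n)\big)+o(1).
\]
For $I=\{1,\dots,n\}$ we have $v_I=1$. This gives $c_0+c_1=0$ and the volume.
\end{proof}

Let $I_1,\dots,I_m$ be a partition of $\{1,\dots,n\}$ with $m\geq3$. We say that it has \emph{sign} $\epsilon\in\{\pm1\}$ if there is $\alpha\in(0,\pi)^m$ with $\sum\alpha_l=\pi$ and $\alpha_l\equiv\epsilon\phi_{I_l}$ modulo $\pi$. In that case we define a function on $L$ by $\Psi=Q_\alpha(v_{I_1},\dots,v_{I_m})$, with the arguments conjugated if $\epsilon=-1$. By Lemmas \ref{lem:torus} and \ref{lem:Wirt}, $\Psi\geq0$.

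We integrate $\Psi$ using Lemma \ref{lem:int}. The terms of order $R^n$ cancel, because $Q_\alpha$ vanishes at $(1,\dots,1)$ and at $(e^{2i\alpha_l})$. Since $e^{-i\alpha_l}(1-e^{2i\alpha_l})=-2i\sin\alpha_l$, what remains is
\begin{equation}\label{eq:flux}
0\leq\int_L\Psi=-2\epsilon c\sum_{l=1}^m(2|I_l|-n)=2n(m-2)\,\epsilon c.
\end{equation}

\subsection{The case $2\leq k\leq n-2$}\label{ss:middle}
We show that this case does not occur. Put $\Phi_j=\phi_1+\dots+\phi_j$.

Suppose first that $\Phi_j\in\pi\Z$ for some $1\leq j<n$, and let $I=\{1,\dots,j\}$. Since $|v_I|\leq1$, Lemma \ref{lem:int} forces $v_I\equiv1$. So $V$ is block diagonal with respect to $I$ and its complement. On $E_0$ we have $V=(1+iD^2f_0)(1-iD^2f_0)^{-1}$, hence $\partial_a\partial_bf_0=0$ for $a\in I$ and $b\notin I$. Integrating along coordinate rays to infinity gives $\nabla f_0=0$. As $L$ is connected and real analytic, it is a plane. This contradicts the hypothesis on its blow-down.

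Otherwise, for $1\leq j\leq n-2$ consider the partition $\{1,\dots,j\}$, $\{j+1\}$, $\{j+2,\dots,n\}$. The representatives in $(0,\pi)$ of its three angles add up to
\[
\pi\big(1+\lfloor\Phi_{j+1}/\pi\rfloor-\lfloor\Phi_j/\pi\rfloor\big)\in\{\pi,2\pi\}.
\]
The partition has sign $+1$ if the sum is $\pi$, and sign $-1$ if it is $2\pi$. Thus $k-1$ of these partitions have sign $-1$, and $n-1-k$ have sign $+1$. Both signs occur, so \eqref{eq:flux} gives $c=0$, and all the functions $\Psi$ vanish.

Fix a point of $L$ and let $\zeta$ lie in the support of its measure $\nu$. By Lemma \ref{lem:Wirt}, for each $j$ the pair $(\zeta_1\cdots\zeta_j,\zeta_{j+1})$ equals $(1,1)$ or $(e^{2i\Phi_j},e^{2i\phi_{j+1}})$. Since $e^{2i\Phi_{j+1}}\neq1$, the same alternative holds for all $j$. So $\zeta$ is $(1,\dots,1)$ or $(e^{2i\phi_j})$. By Lemma \ref{lem:torus}, every tangent plane of $L$ is $P_0$ or $P_\phi$. Again $L$ is a plane, which is a contradiction.

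\subsection{The case $k=1$}
Apply \eqref{eq:flux} to the partition into singletons, which has sign $+1$. If $c\leq0$ then $\Psi\equiv0$, and $L$ is a plane as before. Hence $c>0$. The same applies to a Lawlor neck $N$ asymptotic to $P_0\cup P_\phi$. We may therefore dilate $N$ so that it has the same constant $c$ as $L$.

\smallskip
\noindent\textbf{Step 1:} \emph{$N$ is a graph $x=\nabla u(y)$ over $\R^n\setminus\{0\}$.}
In Example \ref{ex:Lawlor}, $w_j'/w_j$ is a positive multiple of $s\sqrt p+i$. Differentiation shows that $\arg(s\sqrt p+i)=\pi-\sum_l\psi_l$. Hence $\arg w_j'=\pi-\sum_{l\neq j}\psi_l\in(0,\pi)$. So $\Imm w_j$ has positive derivative, and it increases from $0$ to $\infty$. Thus $y:N\to\R^n\setminus\{0\}$ is a diffeomorphism, and $u$ exists because $N$ is Lagrangian and simply connected.

Write the eigenvalues of $D^2u$ as $\cot\alpha_j$ with $\alpha_j\in(0,\pi)$. The sum $\sum\alpha_j$ is continuous, lies in $\pi\Z$, and tends to $\sum\phi_j$ as $|y|\to\infty$. So it equals $\pi$. Lemma \ref{lem:ends} for $N$ shows that $D^2u$ is bounded on $\{|y|\geq1\}$ and that, as $y\to0$,
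\begin{equation}\label{eq:u}
\nabla u=\Big(\frac c{\omega_n}\Big)^{\frac1{n-1}}|y|^{-\frac n{n-1}}y+o\big(|y|^{-\frac1{n-1}}\big),\qquad|D^2u|\leq C|y|^{-\frac n{n-1}}.
\end{equation}
In particular $u\in W^{2,1}_{\mathrm{loc}}(\R^n)$.

\smallskip
\noindent\textbf{Step 2:} \emph{A vector field with nonnegative divergence.}
On $L\cap\{y\neq0\}$, let $X=\sum_j(\partial_ju(y)-x_j)\nabla y_j$. The functions $y_j$ are harmonic on $L$, so
\begin{equation}\label{eq:div}
\dv X=\sum_{j,l}S_{jl}\ip{\nabla y_j}{\nabla y_l}-\sum_j\ip{\nabla x_j}{\nabla y_j},\qquad S=D^2u(y).
\end{equation}
Let $S$ be any value of $D^2u$, and rotate by $\mathrm{SO}(n)$ so that $S=\diag(\cot\alpha_j)$. By \eqref{eq:grad}, the expression in \eqref{eq:div} is $\frac12Q_\alpha(V_{11},\dots,V_{nn})$. By Lemmas \ref{lem:torus} and \ref{lem:Wirt} it is nonnegative, and it vanishes only if the tangent plane is $P_0$ or $\{x=Sy\}$.

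The expression is affine in $S$. Replacing $u$ by a mollification therefore gives a smooth vector field on all of $L$ with nonnegative divergence. For large $R$ we have $y\neq0$ on $\partial L_R$. The divergence theorem and Fatou's lemma now give
\begin{equation}\label{eq:Fatou}
\int_{L_R\cap\{y\neq0\}}\dv X\leq\int_{\partial L_R}|X|.
\end{equation}

\noindent\textbf{Step 3:} \emph{Conclusion.}
On $E_0$, Lemma \ref{lem:ends} and \eqref{eq:u} give $|\nabla u(y)-x|=o(r)$ and $|\nabla y_j|\leq Cr^{-n}$. Each point of $E_1$ lies within $Cr^{-n}$ of $N$, so $|\nabla u(y)-x|\leq Cr^{-n}$ there. Thus $|X|=o(r^{1-n})$ on both ends, and \eqref{eq:Fatou} shows that $\dv X=0$.

Far out on $E_1$ the tangent plane is not $P_0$, so it is the graph of $D^2u(y)$. Hence $x-\nabla u(y)$ is constant there, and by its decay it is zero. So an open subset of $L$ is mapped into $N$, and by analyticity all of $L$ is. The map $L\to N$ is a proper local diffeomorphism and $N$ is simply connected, so it is a diffeomorphism. This proves Theorem \ref{thm:SL}.\qed

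\section{Applications}\label{sec:app}

\subsection{Stationary ancient solutions}

\begin{proof}[Proof of Theorem \ref{thm:static}]
Fix $t<0$ and a point of $L_t$. For large $i$, the corresponding point of the blow-down sequence lies in $B_1\times[-2,0)$. The Lagrangian angle is scale invariant, so by Theorem \ref{thm:local} its value at this point lies in the finite set $\Theta$. Hence $\theta$ is locally constant, and $H=J\nabla\theta=0$. Each component is special Lagrangian when oriented by $\Ree(e^{-i\theta}\Omega)$.
\end{proof}

\subsection{Transverse pairs of planes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:static}(i), $L_t$ is a fixed minimal Lagrangian $L$ with blow-down $P_1\cup P_2$. By the monotonicity formula for minimal submanifolds, $L$ has bounded area ratios and density $2$ at infinity. Moreover each component has density at least $1$ at infinity, with equality only for a plane. If $L$ is disconnected, it thus consists of two planes parallel to $P_1$ and $P_2$. By transversality we are in case (a).

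If $L$ is connected, it is special Lagrangian. For $n\geq3$, Theorem \ref{thm:SL} gives (b). For $n=2$ we use \cite[Theorem 6.8]{LLS}, which classifies special Lagrangians in $\C^2$ with bounded area ratios whose blow-down is two planes counted with multiplicity. They are pairs of planes, Lawlor necks as in Example \ref{ex:Lawlor}, and hyperk\"ahler rotations of parabolas. A pair of planes is disconnected, and a parabola blows down to a double plane. So (b) holds again.
\end{proof}

\subsection{Tangent flows}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Apply Theorem \ref{thm:local} to the blow-up sequence. The supremum of $\dist(\theta,\Theta)$ over $B_{1/\sigma_i}(x_0)\times[T-2\sigma_i^{-2},T)$ tends to zero, which is the first assertion.

Now suppose that the tangent flow consists of pairwise transverse planes $P_1,\dots,P_N$ with distinct angles $\vartheta_j\in\R/\pi\Z$. For large $i$, the flow $L^i_s$ in $B_1\times[-2,0)$ is the disjoint union of $N$ open and closed pieces, with $\theta$ close to $\vartheta_j$ on the $j$th piece. Each piece is a mean curvature flow which is proper in $B_1$.

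Away from the origin, the $j$th piece converges smoothly to $P_j$ by Lemma \ref{lem:White}. Also $\mu^i_s(B_r)\to N\omega_nr^n$ for every $r$, so no area concentrates at the origin. Thus the $j$th piece converges to $P_j\cap B_1$ with multiplicity one. Lemma \ref{lem:White} then bounds its curvature on $B_{1/2}\times[-1,0)$. Fixing one large $i$ and scaling back completes the proof.
\end{proof}

\end{document}
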